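\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{\textbf{$q$-Isometries of Optimal Size for Frames and Embeddings of Subspaces of $L_q$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
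This paper studies how many weighted coordinates are needed to preserve the $l_q$ (quasi)norm on an arbitrary $n$-dimensional subspace. We introduce the conic width of a family of nonnegative vectors and show that it controls sparsification without logarithmic loss. We then bound this width by reading random stable measurements through a bounded nonconvex gauge. It follows that for $0<q\leq2$, $Cn/\delta^2$ coordinates preserve $\|\cdot\|_q^q$ within $1\pm\delta$, where $C$ is absolute.

The conic width also applies to $q>2$, where we show that $C(q,\delta)n^{q/2}$ coordinates suffice. Hence for every $0<q<\infty$, each $n$-dimensional subspace of $L_q$ embeds almost isometrically into $l_q^m$ with $m=O(n^{\max\{1,q/2\}})$. This order is optimal. It removes the logarithmic factors from the theorems of Bourgain--Lindenstrauss--Milman, Talagrand and Schechtman--Zvavitch.

\smallskip\noindent{\bf Keywords.} $q$-isometry, Frames, Subspaces of $L_q$, Sparsification, Sampling discretization, Stable measurements.
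\end{abstract}

\section{Introduction}
\subsection{Background}
Replacing a large system of measurements by a small weighted subsystem is a basic task in Banach space theory, approximation theory and numerical linear algebra. Let $D\in\mR^{n\times d}$ have columns $a_1,\dots,a_d$, and let $0<\delta<1$. We seek weights $\omega_i\geq0$, at most $m$ of them nonzero, such that
\[
(1-\delta)\|D^*f\|_q^q\leq\sum_{i=1}^d\omega_i|\la a_i,f\ra|^q\leq(1+\delta)\|D^*f\|_q^q
\quad\mbox{for all }f\in\mR^n. \tag{$S_q$}
\]
A bound on $m$ that depends only on $n,q,\delta$ gives an embedding of every $n$-dimensional subspace of $L_q$ into $l_q^m$. In general one needs $m\geq n$. For $q>2$ and $\delta\le 1/2$, a Euclidean subspace already forces $m\geq c_qn^{q/2}$ \cite{BDGJN}.

Following Schechtman \cite{S87}, upper bounds were obtained by random sampling after a change of density. For fixed $q$ and $\delta$ they have the following orders.
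\begin{center}
\begin{tabular}{lll}
$0<q<1$ & $n\log n\,(\log\log n)^2$ & \cite{SZ,Zv}\\
$q=1$ & $n\log n$ & \cite{T90}\\
$1<q<2$ & $n\log n\,(\log\log n)^2$ & \cite{T95}\\
$q>2$ & $n^{q/2}\log n$ & \cite{BLM}
\end{tabular}
\end{center}
Whether the logarithms are necessary is a long-standing question; see the surveys \cite{JS,KKLT}. They were removed for $q=2$ by Batson, Spielman and Srivastava \cite{BSS}, and then for even integers $q$ by Schechtman \cite{S11}. Recently, Reis and Rothvoss \cite{RR26} obtained $m=O(n\delta^{-2}\log(1/\delta))$ for $q=1$ through volumes of zonotopes.

A logarithm of another origin was studied by Lin and Li \cite{LL}, who built on Chartrand and Staneva \cite{CS}. They showed that a Gaussian matrix has the restricted $q$-isometry property adapted to a frame once it has $O(s+qs\log(d/s))$ rows. The law of a Gaussian measurement depends only on the norm of the signal, so this norm can be read through any gauge $|t|^q$. As the gauge becomes flatter, the logarithm disappears and only the dimension count remains.

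\subsection{Main contribution}
A flat gauge also appears in our treatment of $(S_q)$, which is not considered in \cite{LL}. We use $q$-stable measurements, and we read them through the bounded gauge $1-e^{-t^2/2}$, a smooth version of the limiting $l_0$ gauge. This gives our first result.

\begin{thm}\label{main1}
There is an absolute constant $C$ such that for all $0<q\leq2$, $0<\delta<1$ and $D\in\mR^{n\times d}$, property $(S_q)$ holds with
\[m\leq Cn/\delta^2.\]
\end{thm}

\begin{rem}
\begin{enumerate}
\item The bound does not depend on $q$, on $d$, or on the frame bounds of $D$.
\item The order $n/\delta^2$ is optimal for $(S_q)$ when $n$ is large. Indeed, if $D$ is the incidence matrix of a graph, then $(S_q)$ preserves all cuts, and this may require $cn/\delta^2$ edges \cite{CKST}.
\end{enumerate}
\end{rem}

The proof rests on the following quantity. Throughout, $\xi$ is a vector of independent uniform signs.

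\begin{definition}[Conic width]
For a nonempty bounded $\cT\subset\mR^d$ let $w(\cT)=\mE\sup_{y\in\cT}\la\xi,y\ra$. The conic width of $\cG\subset\mR_+^d$ is
\[w_c(\cG)=w\big(\cone(\cG)\cap[0,1]^d\big),\]
where $\cone(\cG)$ is the set of finite nonnegative combinations of elements of $\cG$.
\end{definition}

In Section 2 we first show that a small conic width implies sparsification. We then estimate the conic width of
\[\cG_q(D)=\big\{(|\la a_i,f\ra|^q)_{i\leq d}: f\in\mR^n\big\}.\]

Several ingredients come from earlier work. Iterating fractional partial colourings, and deducing two-sided estimates from one-sided ones, is the strategy of Reis and Rothvoss \cite{RR20,RR26}. Our pigeonhole step follows the partial colouring method of Beck and Spencer \cite{Sp}. The concavity step is modelled on Milman and Pajor \cite{MP}, and the linear maximization follows Eldan and Singh \cite{ES}. The use of stable variables to encode $l_q$ norms is classical \cite{BDK,In}.

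\subsection{Large exponents and the limit $q=0$}
There are no $q$-stable variables for $q>2$. In Section 3 we bound the conic width in this range by a covering argument, with the following outcome.

\begin{thm}\label{main2}
Let $q>2$ and $\ell=\max\{2,\lceil8/(q-2)\rceil\}$.There is a constant $C_q$ such that for all $0<\delta<1$ and $D\in\mR^{n\times d}$, property $(S_q)$ holds with
\[m\leq C_q\,\delta^{-2\ell-18}\,n^{q/2}.\]
\end{thm}

\begin{corollary}\label{cor}
Let $0<q<\infty$ and $0<\delta<1$. Every $n$-dimensional subspace of a real or complex $L_q$ space is $(1+\delta)$-isomorphic to a subspace of $l_q^m$, where
\[m\leq C(q,\delta)\,n^{\max\{1,q/2\}}.\]
The embedding can be chosen to consist of weighted point evaluations.
\end{corollary}

The method also covers $q=0$ in a purely combinatorial form. The \emph{chain length} of a family $\mathcal F$ of sets is the largest $k$ for which there are elements $i_1,\dots,i_k$ and sets $F_1,\dots,F_k\in\mathcal F$ with $i_l\in F_l$, and $i_j\notin F_l$ for $j<l$. For example, the supports of the words of an $n$-dimensional linear code over any field have chain length at most $n$.

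\begin{thm}\label{main3}
Let $\mathcal F$ be a family of subsets of $\{1,\dots,d\}$ with chain length at most $n$, where $n\ge1$. Let $\pi\in\mR_+^d$ and $0<\delta<1$. There is $\pi'\in\mR^d_+$ with at most $Cn/\delta^2$ nonzero entries such that
\[(1-\delta)\sum_{i\in F}\pi_i\leq\sum_{i\in F}\pi'_i\leq(1+\delta)\sum_{i\in F}\pi_i\quad\mbox{for all }F\in\mathcal F.\]
\end{thm}

\begin{rem}
\begin{enumerate}
\item With additional logarithmic factors, Theorem \ref{main3} is due to Khanna, Putterman and Sudan \cite{KPS} for linear codes over finite fields, and to Brakensiek and Guruswami \cite{BG} in general.
\item We know of no earlier bound of optimal order in $n$ for $(S_q)$ when $q$ is neither $1$ nor an even integer. The preprint \cite{RR26} is quoted from memory, and we have not surveyed the work that followed it. We claim no priority for $q=1$, or for the cases of Theorem \ref{main3} concerning binary codes and hypergraph cuts.
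\end{enumerate}
\end{rem}

\subsection{Notation}
We write $[d]=\{1,\dots,d\}$. The indicator vector of $S$ is $1_S$, the all-ones vector is $\mathbf 1$, and $v_S$ is the restriction of $v$ to $S$. The number of nonzero entries of $v$ is $\|v\|_0$. Inequalities between vectors are coordinatewise. For $\mu\in\mR_+^d$ we put $\mu\cG=\{(\mu_ig_i)_{i\le d}:g\in\cG\}$. Matrices carry the trace inner product and the Frobenius norm $\|\cdot\|_F$. The letter $C$ stands for a constant that may change from line to line. It is absolute in Section 2 and may depend on $q$ in Section 3.

\section{Sparsification via the conic width}
In this section we prove Theorems \ref{main1} and \ref{main3}. The width $w$ does not change under translation or under passage to the convex hull. We also need the following standard facts; see \cite[Theorem 4.12]{LT} and \cite[Chapters 2 and 8]{Ve}.
\begin{itemize}
\item[(F1)] Applying an $L$-Lipschitz function to each coordinate multiplies $w$ by at most $L$.
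\item[(F2)] The indicator vectors of a family of subsets of $[N]$ with VC dimension at most $k$ have width at most $C\sqrt{kN}$.
\item[(F3)] A finite set $\cT\subset[0,1]^N$ has $w(\cT)\leq\sqrt{2N\log|\cT|}$.
\item[(F4)] For $0<t\leq N$, a family of subsets of $[N]$ with VC dimension at most $t$ has at most $\sum_{j\leq t}\binom Nj\leq(eN/t)^t$ members (Sauer--Shelah).
\item[(F5)] For $t>0$, at most $(e(1+N/t))^t$ vectors in $\mathbb Z_+^N$ have sum at most $t$.
\end{itemize}

\subsection{Sparsification results based on the conic width}
The following criterion is common to all our results.

\begin{thm}\label{crit}
Let $\cG\subset\mR_+^d$, $k\geq1$ and $0<\alpha\leq1/2$. Assume that
\begin{equation}\label{cond}
w_c(\mu\cG)\leq k^\alpha\|\mu\|_0^{1-\alpha}\quad\mbox{for all }\mu\in\mR_+^d.
\end{equation}
Then for each $0<\delta<1$ there is $\omega\in\mR_+^d$ with $\|\omega\|_0\leq C_\alpha k\delta^{-1/\alpha}$ and
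\[(1-\delta)\la\mathbf1,g\ra\leq\la\omega,g\ra\leq(1+\delta)\la\mathbf1,g\ra\quad\mbox{for all }g\in\cG.\]
Here $C_\alpha$ depends only on $\alpha$.
\end{thm}

The proof needs three lemmas and is given in Subsection 2.4.

\subsection{Random stable measurements implying small conic width}
We now show that for $q\le2$ the conic width is governed by the dimension alone.

\begin{lemma}\label{stable}
For $0<q\leq2$ and $D\in\mR^{n\times N}$ we have $w_c(\cG_q(D))\leq C\sqrt{nN}$.
\end{lemma}
\begin{proof}
Let $y\in\cone(\cG_q(D))\cap[0,1]^N$. By homogeneity, $y_i=\sum_j|\la a_i,f_j\ra|^q$ for finitely many $f_j\in\mR^n$. Let $\theta_j$ be independent variables with characteristic function $e^{-|t|^q}$, and put $Z=\sum_j\theta_jf_j$. Then
\[\mE\cos(t\la a_i,Z\ra)=e^{-|t|^qy_i}.\]
Replacing $t$ by an independent standard Gaussian $\gamma$ gives
\[\mE\, e^{-\la a_i,Z\ra^2/2}=\Phi(y_i),\qquad\mbox{where }\Phi(u)=\mE\, e^{-|\gamma|^qu}.\]
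Let $\varrho>0$ be independent of $Z$, with $\mP(\varrho\geq t)=e^{-t^2/2}$ for $t\geq0$. Then
\[\Phi(y_i)=\mP\big(|\la a_i,Z/\varrho\ra|\leq1\big).\]
Thus $(\Phi(y_i))_{i\le N}$ is a convex combination of the indicator vectors of the sets $\{i:|\la a_i,z\ra|\leq1\}$, $z\in\mR^n$. These sets are cut out by intersections of two half-spaces, so their VC dimension is at most $Cn$. By (F2), the set of all vectors $(\Phi(y_i))_{i\le N}$ has width at most $C\sqrt{nN}$.

For $0\leq u\leq1$ and $0<q\leq2$,
\[-\Phi'(u)=\mE|\gamma|^qe^{-|\gamma|^qu}\geq e^{-4}\,\mP(1\leq|\gamma|\leq2).\]
Hence $\Phi^{-1}$ is Lipschitz on $\Phi([0,1])$ with an absolute constant, and (F1) gives the result.
\end{proof}

\subsection{Proofs of Theorems \ref{main1} and \ref{main3}}
Apart from zero coordinates, $\mu\cG_q(D)$ equals $\cG_q(D')$, where $D'$ has the columns $\mu_i^{1/q}a_i$, $i\in\supp\mu$. By Lemma \ref{stable}, condition \eqref{cond} holds with $\alpha=1/2$ and $k=Cn$. Theorem \ref{crit} now gives Theorem \ref{main1}.

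For Theorem \ref{main3}, let $\cG=\{1_F:F\in\mathcal F\}$ and fix $\mu\in\mR_+^d$. To each family of times $E_F\in(0,\infty]$, $F\in\mathcal F$, associate the set
\[U=\{i:E_F\leq\mu_i\mbox{ for some }F\ni i\}\subset\supp\mu.\]
The sets $U$ have VC dimension at most $n$. To see this, suppose that they shatter $\{i_1,\dots,i_k\}$, where $\mu_{i_1}\geq\dots\geq\mu_{i_k}$. For each $l$, some $U$ contains $i_l$ and no other $i_j$. For this $U$ there is $F_l\ni i_l$ with $E_{F_l}\leq\mu_{i_l}$, and $F_l$ cannot contain $i_j$ for $j<l$. So $k\leq n$.

Now let $y_i=\mu_i\sum_Fc_F1_F(i)\leq1$ with $c_F\geq0$. If the $E_F$ are independent exponential variables with rates $c_F$, then $\mP(i\in U)=1-e^{-y_i}$. As in Lemma \ref{stable}, (F1) and (F2) give $w_c(\mu\cG)\leq C\sqrt{n\|\mu\|_0}$. We apply Theorem \ref{crit} to $\pi\cG$ and set $\pi_i'=\omega_i\pi_i$. \qed

\subsection{Proof of Theorem \ref{crit}}
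Our aim is to delete a fixed proportion of the coordinates at a small relative error. In the next three lemmas, $N\geq100$, $\rho\geq N^{-1/2}$, and $\cH\subset\mR_+^N$ satisfies
\begin{equation}\label{standing}
w_c(1_S\cH)\leq\rho N\quad\mbox{for all }S\subset[N].
\end{equation}
Let
\[\cC=\{z\in\mR^N:\la z,g\ra\geq0\mbox{ for all }g\in\cH\}.\]
This is a closed convex cone containing $\mR_+^N$. For $z\in\cC$ and $T\subset[N]$ put
\[\cK_T(z)=\{v\in[-1,1]^N:v_T=0,\ z+v\in\cC,\ z-v\in\cC\}.\]
The last two conditions say that $|\la v,g\ra|\leq\la z,g\ra$ for all $g\in\cH$. We want $\cK_T(z)$ to be large when $z$ is a small multiple of $\mathbf 1$. We first find a $z$ that is small in one prescribed direction.

\begin{lemma}[Consequence of the conic width]\label{pigeon}
Let $|T|\leq N/4$, and let $\lambda\in\mR^N_+$ satisfy $\|\lambda\|_1=1$. There is $z\in\cC$ with
\[\la\lambda,z\ra\leq820\rho\quad\mbox{and}\quad w(\cK_T(z))\geq N/200.\]
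\end{lemma}
\begin{proof}
Let $S=\{i\notin T:\lambda_i\leq4/N\}$ and $s=|S|$, so that $s\geq N/2\geq50$. Vectors in $\mR^S$ are extended by zero. For $\xi\in\{\pm1\}^S$ let
\[h(\xi)=\sup\{-\la\xi,y\ra:y\in\cone(1_S\cH),\ y_i\leq1\mbox{ for }i\in S\}.\]
The point $y=0$ satisfies the inequality constraints strictly. By Lagrange duality there is $\beta\in\mR_+^S$ such that
\[-\la\xi+\beta,y\ra+\|\beta\|_1\leq h(\xi)\quad\mbox{for all }y\in\cone(1_S\cH).\]
Taking $y=0$, and then letting $y$ tend to infinity along rays, we obtain
\[\|\beta\|_1\leq h(\xi),\qquad\xi+\beta\in\cC.\]

We have $h\geq0$, $\mE h\leq\rho N$ and $\mE\la\lambda,\xi\ra^2\leq4/N\leq4\rho^2$. By Markov's inequality, at least $2^{s-1}$ sign vectors satisfy
\[h(\xi)\leq4\rho N\quad\mbox{and}\quad\la\lambda,\xi\ra\leq4\rho.\]
For each of them, the integers $b_i=\lfloor\beta_i/(800\rho)\rfloor$ have sum at most $s/100$. By (F5) there are at most $(101e)^{s/100}\leq1.06^s$ possibilities for $b$. Hence a set $\mathcal A$ of at least $2^{s-1}1.06^{-s}$ of these sign vectors shares the same $b$. Put $\bar\beta=800\rho(b+1_S)$. For $\xi\in\mathcal A$ we have $\beta\leq\bar\beta\leq\beta+800\rho1_S$, and therefore
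\begin{equation}\label{common}
\xi+\bar\beta\in\cC,\qquad\la\lambda,\xi+\bar\beta\ra\leq4\rho+16\rho+800\rho.
\end{equation}

The midpoint of two sign vectors takes at most $3^s$ values. So some $\zeta$ is the midpoint of at least
\[|\mathcal A|^23^{-s}\geq\frac14\Big(\frac4{3\cdot1.06^2}\Big)^s\geq1.1^s\]
ordered pairs $(\xi,\xi')\in\mathcal A^2$. Let $z=\zeta+\bar\beta$. By \eqref{common}, $z\in\cC$ and $\la\lambda,z\ra\leq820\rho$. Moreover, for each of these pairs the vector $v=(\xi-\xi')/2$ belongs to $\cK_T(z)$.

These vectors $v$ are distinct sign vectors on the common support $\{i\in S:\zeta_i=0\}$. Since $1.1^s>(100e)^{s/100}$, (F4) gives a set $I$ with $|I|>s/100$ on which they realize every sign pattern. Given uniform signs $\sigma\in\{\pm1\}^N$, choose such a $v$ with $v_I=\sigma_I$, as a function of $\sigma_I$ alone. Then $\mE\la\sigma,v\ra=|I|\geq N/200$.
\end{proof}

Concavity allows us to treat all directions at once.

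\begin{lemma}[Two-sided estimate]\label{two}
If $|T|\leq N/4$, then $w(\cK_T(821\rho\mathbf1))\geq N/200$.
\end{lemma}
\begin{proof}
For $z,z'\in\cC$ and $0\leq t\leq1$,
\[\cK_T(tz+(1-t)z')\supset t\cK_T(z)+(1-t)\cK_T(z').\]
Hence the nonempty set $\mathcal Z=\{z\in\cC:w(\cK_T(z))\geq N/200\}$ is convex. Suppose that it misses the open set $\{z:\max_iz_i<821\rho\}$. Then some $\lambda\neq0$ separates the two sets and is bounded above on the open one. This forces $\lambda\geq0$. Normalizing $\|\lambda\|_1=1$, we get $\la\lambda,z\ra\geq821\rho$ on $\mathcal Z$, contrary to Lemma \ref{pigeon}. So some $z\in\mathcal Z$ satisfies $z\leq821\rho\mathbf1$, and then $\cK_T(z)\subset\cK_T(821\rho\mathbf1)$.
\end{proof}

\begin{lemma}[Partial colouring]\label{partial}
There are absolute constants $c_1,C_1>0$ and a vector $v\in[-1,1]^N$, with at least $c_1N/2$ entries equal to $-1$, such that
\begin{equation}\label{pc}
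|\la v,g\ra|\leq C_1\rho\la\mathbf1,g\ra\quad\mbox{for all }g\in\cH.
\end{equation}
\end{lemma}
\begin{proof}
Let $\Phi_T(\sigma)=\max\{\la\sigma,u\ra:u\in\cK_T(821\rho\mathbf1)\}$. Changing one sign of $\sigma$ changes $\Phi_T$ by at most $2$. For $|T|\leq N/4$, Lemma \ref{two} and the bounded differences inequality give
\[\mP(\Phi_T(\sigma)\leq N/400)\leq e^{-N/320000}.\]
Fix $0<c_1\leq1/4$ with $c_1\log(e/c_1)<1/320000$. By a union bound, there is a sign vector $\sigma$ with $\Phi_T(\sigma)>N/400$ for all $|T|\leq c_1N$.

Put $C_1=400\cdot821$. Let $v$ maximize $\la\sigma,v\ra$ over the vectors in $[-1,1]^N$ that satisfy \eqref{pc}, and let $T=\{i:|v_i|=1\}$. Suppose that $|T|\leq c_1N$. Then there is $u\in400\cK_T(821\rho\mathbf1)$ with $\la\sigma,u\ra>N\geq\la\sigma,v\ra$. The vector $u$ satisfies \eqref{pc} and vanishes on $T$. So for small $t>0$, the vector $(1-t)v+tu$ is feasible and has a larger objective value, which is impossible. Hence $|T|>c_1N$, and either $v$ or $-v$ has the required property.
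\end{proof}

We now finish the proof of Theorem \ref{crit}. Put $m=C_\alpha k\delta^{-1/\alpha}$ with $C_\alpha\geq100$, and start from $\omega=\mathbf1$. As long as $N=\|\omega\|_0>m$, let $\cH$ be the restriction of $\omega\cG$ to $\supp\omega$. By \eqref{cond}, condition \eqref{standing} holds with $\rho=(k/N)^\alpha\geq N^{-1/2}$. Take $v$ from Lemma \ref{partial} and replace $\omega_i$ by $(1+v_i)\omega_i$.

Each step multiplies $N$ by at most $1-c_1/2$. It multiplies every $\la\omega,g\ra$ by a factor between $1-C_1\rho$ and $1+C_1\rho$. The sum of $C_1\rho$ over all steps is at most
\[\frac{C_1(k/m)^\alpha}{1-(1-c_1/2)^\alpha}\leq\frac\delta2\]
if $C_\alpha$ is large enough. So the total factor lies between $1-\delta/2$ and $e^{\delta/2}\leq1+\delta$. \qed

\section{Exponents larger than two}
In this section we prove Theorem \ref{main2} and Corollary \ref{cor}. We fix $q>2$, take $\ell$ as in Theorem \ref{main2}, and put $\alpha=1/(2\ell+18)$.

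\subsection{Conic width estimate for $q>2$}
The next result takes the place of Lemma \ref{stable}.

\begin{thm}\label{large}
For every $D\in\mR^{n\times N}$,
\[w_c(\cG_q(D))\leq CN\big(n^{q/2}/N\big)^\alpha.\]
\end{thm}

We prove it in Subsection 3.3, after drawing the consequences.

\subsection{Proofs of Theorem \ref{main2} and Corollary \ref{cor}}
As in Subsection 2.3, weights can be absorbed into the columns of $D$. Theorem \ref{large} therefore gives \eqref{cond} with $k=Cn^{q/2}$, and Theorem \ref{main2} follows from Theorem \ref{crit}.

For the corollary, fix representatives $\varphi_1,\dots,\varphi_n$ of a basis of the subspace of $L_q(\mu)$, and put $a(t)=(\varphi_j(t))_{j\le n}$. On the Euclidean unit sphere, the function
\[f\mapsto\int|\la a(t),f\ra|^q\,\mathrm d\mu(t)\]
is strictly positive, and it is a Bochner integral in the space of continuous functions. It can thus be approximated, with arbitrarily small relative error, by a finite sum $\sum_ic_i|\la a(t_i),f\ra|^q$ with $c_i\geq0$. In the real case we apply Theorem \ref{main1} or \ref{main2} to this sum, with a suitably smaller $\delta$. In the complex case we apply it to the functionals $\mathrm{Re}\la a(t_i),f\ra$ on $\mR^{2n}$, and then average the resulting inequalities over all unimodular multiples of $f$. \qed

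\subsection{Proof of Theorem \ref{large}}
We may assume that $D$ has rank $n$ and that $R_0=N/n^{q/2}\geq1$. An invertible change of variables does not alter $\cG_q(D)$. By John's theorem, applied to the smallest ellipsoid containing all $\pm a_i$, we may therefore assume that
\begin{equation}\label{john}
\|a_i\|_2\leq1,\qquad\sum_i\pi_ia_ia_i^*=\frac1nI
\end{equation}
for some probability vector $\pi$.

We first separate the scales. Let $\phi(t)=|t|^q(1-|\log_2|t||)_+$, with $\phi(0)=0$. This function is nonnegative, bounded and Lipschitz, and it vanishes for $|t|\leq1/2$. Moreover,
\begin{equation}\label{unity}
|t|^q=\sum_{\tau\in\{1,1/2,1/4,\dots\}}\tau^q\phi(t/\tau)\quad\mbox{for }|t|\leq1.
\end{equation}
For $R\geq1$ and $0<\tau\leq1$, let $\cY(R,\tau)$ be the set of all $y\in[0,1]^N$ of the form
\[y_i=\tau^q\int\phi(\la a_i,x\ra/\tau)\,\mathrm d\nu(x),\]
where $\nu$ is a finitely supported positive measure of mass at most $2N/R$ on the set $\{x:\|x\|_2=1,\ \|D^*x\|_q^q\leq R\}$.

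\begin{lemma}[Separation of scales]\label{scales}
We have
\[w_c(\cG_q(D))\leq\sum_{j,l\geq0}w\big(\cY(2^jR_0,2^{-l})\big).\]
\end{lemma}
\begin{proof}
Write $y\in\cone(\cG_q(D))\cap[0,1]^N$ as $y_i=\int|\la a_i,x\ra|^q\,\mathrm d\nu(x)$, with $\nu$ finitely supported on the unit sphere. By \eqref{john} and Jensen's inequality, $\sum_i\pi_i|\la a_i,x\ra|^q\geq n^{-q/2}$ for every unit vector $x$. Integrating, we see that $\nu$ has mass at most $n^{q/2}=N/R_0$. Also $\int\|D^*x\|_q^q\,\mathrm d\nu\leq N$.

Split the sphere into the set $\{\|D^*x\|_q^q\leq R_0\}$ and the sets $\{R/2<\|D^*x\|_q^q\leq R\}$ with $R=2^jR_0$, $j\geq1$. The piece with parameter $R$ has mass at most $2N/R$. By \eqref{unity}, $y$ is a sum of nonnegative vectors, one from each $\cY(2^jR_0,2^{-l})$.
\end{proof}

We shall bound each term by (F3). A vector $D^*x$ can be described approximately by naming a few columns of $D$, but naming a column costs $\log N$. This cost can be avoided if each named column affects only a few coordinates. The next lemma achieves this up to a remainder of the same type, which for large $L$ has a smaller Euclidean norm.

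\begin{lemma}[Splitting off a sparse matrix]\label{split}
Let $r\geq2$, $0<\ve\leq1/2$, $\Gamma\geq1$ and $B\geq\max\{\Gamma,1/\ve\}$, and let $L\geq2$ be an integer. Let $A$ be a matrix whose rows are indexed by $V\subset[N]$ and have Euclidean norm at most $1$. Then there exist
\begin{itemize}
\item a set $V'\subset V$ with $|V\setminus V'|\leq3\ve N$,
\item a matrix $A'$ whose rows are indexed by $V'$ and have norm at most $1$,
\item a $V'\times V'$ matrix $\Psi$ with at most $B^{10rL}$ nonzero entries per column,
\end{itemize}
with the following property. Whenever $\|x\|_2^2\leq\Gamma$ and $\|Ax\|_r\leq B$, there are $c\in\mathbb Z^{V'}$ and $x'$ such that
\[\|(Ax)_{V'}-\Psi c-A'x'\|_\infty\leq4\]
and
\[\|c\|_1\leq\frac{2\Gamma}\ve,\qquad\|x'\|_2^2\leq\frac{4\Gamma}{\ve L},\qquad\|A'x'\|_{4rL}\leq B^7.\]
\end{lemma}
\begin{proof}
For a square matrix $S$ and $0\leq\theta<1$, let $\|S\|_{(\theta)}$ be the largest $l_{1/(1-\theta)}$ norm of a row or column of $S$. This norm is nonincreasing in $\theta$. Young's inequality for kernels \cite[Theorem 0.3.1]{So} states that for $p\geq1$,
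\begin{equation}\label{young}
\|Sv\|_{\tilde p}\leq\|S\|_{(\theta)}\|v\|_p\quad\mbox{if }1/\tilde p=1/p-\theta\geq0.
\end{equation}
Applying it to columns and rows gives $\|ST\|_{(\theta+\theta')}\leq\|S\|_{(\theta)}\|T\|_{(\theta')}$ when $\theta+\theta'<1$. Put $h=1/(2rL)$, $r'=4rL$ and $M=4B/\ve\leq4B^2$.

\emph{Step 1: regularization.} For $t=1,\dots,L$, let $E_t$ minimize $\|A-EA\|_F$ subject to $\|E\|_{(th)}\leq1/B$, and put $P_t=A-E_tA$. Then $\|P_t\|_F^2\leq\|A\|_F^2\leq N$. The optimality condition is $\la P_t,(E-E_t)A\ra\leq0$ for all feasible $E$. Hence, for every $S$,
\[\la P_t,SA\ra\leq B\|S\|_{(th)}\la P_t,A-P_t\ra\leq BN\|S\|_{(th)}.\]
If $s<t$, then $\|S-SE_s\|_{(th)}\leq2\|S\|_{(h)}$, and so
\[\la P_tP_s^*,S\ra=\la P_t,(S-SE_s)A\ra\leq2BN\|S\|_{(h)}.\]
By transposition the same bound holds for $s>t$. Define
\[\bar P=\frac1L\sum_tP_t,\qquad P'=\frac1L[P_1|\cdots|P_L],\]
and
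\[K=\bar P\bar P^*-P'P'^*=\frac1{L^2}\sum_{s\neq t}P_tP_s^*.\]
Then $K$ is symmetric and
\begin{equation}\label{kernel}
\la K,S\ra\leq2BN\|S\|_{(h)}\quad\mbox{for all }S.
\end{equation}

\emph{Step 2: choice of $V'$.} Start with $V'=V$ and $S=0$. Suppose that for some $i\in V'$, row $i$ of $K$ restricted to $V'$ has $l_{1/h}$ norm greater than $M$. Fill row $i$ of $S$ with a unit vector of $l_{1/(1-h)}$, supported on $V'$, whose inner product with that row exceeds $M$. Remove $i$ from $V'$. Remove also every index whose column in $S$ now has $l_{1/(1-h)}$ norm at least $1$. Repeat as long as possible.

If $n_1$ rows are filled, then at most $n_1$ indices are removed because of their columns, and $\|S\|_{(h)}\leq2$. By \eqref{kernel}, $n_1M\leq4BN$, that is, $n_1\leq\ve N$. Finally, remove the indices whose row in $P'$ has squared norm greater than $1/(\ve L)$. Since $\|P'\|_F^2\leq N/L$, there are at most $\ve N$ of them. Thus $|V\setminus V'|\leq3\ve N$.

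From now on we restrict the rows of $\bar P$ and $P'$, and the rows and columns of $K$, to $V'$. By the Cauchy--Schwarz inequality, the rows of $\bar P$ have squared norm at most $1/\ve$. So the rows of $U=[\bar P|P']$ have squared norm at most $2/\ve$. Also $\|K\|_{(1-h)}\leq M$. If $p$ is the exponent conjugate to $r'=2/h$, then \eqref{young} gives
\begin{equation}\label{Kbound}
\|Kv\|_{r'}\leq M\|v\|_p.
\end{equation}
Put $A'=\sqrt{\ve L}\,P'$. Let $K_0$ be obtained from $K$ by replacing the entries of modulus at most $1/\Gamma$ by zero, and put $\Psi=(\ve/2)K_0$. Each column of $\Psi$ has at most $(M\Gamma)^{2rL}\leq B^{10rL}$ nonzero entries.

\emph{Step 3: choice of $c$ and $x'$.} Fix $x$ as in the statement. We run a version of the perceptron iteration \cite{No}. For $v\in\mR^{V'}$ let
\[z=(x,0)-U^*v,\qquad e=Uz=\bar Px-Kv-2P'P'^*v.\]
We start from $v=0$, so that $\|z\|_2^2\leq\Gamma$. Fix $\kappa>0$ such that $\kappa\|U^*u\|_2^2\leq M\Gamma$ whenever $\|u\|_p=1$. We perform the following moves while either is possible.
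\begin{enumerate}
\item If $|e_i|>1$ for some $i$, add $(\ve/2)\,\mathrm{sign}(e_i)$ to $v_i$. This lowers $\|z\|_2^2$ by at least $\ve-(\ve^2/4)(2/\ve)=\ve/2$.
\item If $\|e\|_{r'}>M\Gamma$, choose $u$ with $\|u\|_p=1$ and $\la u,e\ra>M\Gamma$, and add $\kappa u$ to $v$. This lowers $\|z\|_2^2$ by at least $\kappa M\Gamma$.
\end{enumerate}
The process stops after at most $2\Gamma/\ve$ moves of the first kind and $1/(\kappa M)$ moves of the second kind. At that point $v=v_1+v_2$, where $v_1=(\ve/2)c$ with $c$ an integer vector, and
\[\|v_1\|_1\leq\Gamma,\qquad\|v_2\|_p\leq1/M,\qquad\|e\|_\infty\leq1,\qquad\|e\|_{r'}\leq M\Gamma.\]
Put $x'=2P'^*v/\sqrt{\ve L}$. Since $-P'^*v$ is the second block of $z$, we have $\|x'\|_2^2\leq4\Gamma/(\ve L)$. With $e'=(L^{-1}\sum_tE_tAx)_{V'}$, the definition of $e$ gives
\begin{equation}\label{identity}
(Ax)_{V'}=e'+e+Kv_1+Kv_2+A'x'.
\end{equation}
Because $th\leq1/(2r)$, inequality \eqref{young} gives $\|e'\|_{r'}\leq\|e'\|_{2r}\leq1$. By \eqref{Kbound}, $\|Kv_2\|_{r'}\leq1$ and $\|Kv_1\|_{r'}\leq M\Gamma$. Moreover, $\|Kv_1-\Psi c\|_\infty\leq\|v_1\|_1/\Gamma\leq1$. Now \eqref{identity} yields the required $l_\infty$ bound. It also yields
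\[\|A'x'\|_{r'}\leq B+2+2M\Gamma\leq B+2+8B^3\leq B^7,\]
since $B\geq2$.
\end{proof}

When Lemma \ref{split} is iterated, the matrices become less sparse while the vectors $c$ become shorter. These two effects nearly cancel, which leads to the following estimate.

\begin{lemma}[Covering estimate]\label{cover}
Let $R\geq1$, $0<\tau\leq1$ and $0<\ve\leq1/2$. There is a set $\mathcal N\subset[0,1]^N$ with
\[\log|\mathcal N|\leq CN\ve^{-\ell-7}\big(\tau^{q-2}/R\big)^{1/2}\]
such that each $y\in\cY(R,\tau)$ is within $l_1$ distance $C\ve N$ of $\mathcal N$.
\end{lemma}
\begin{proof}
Put
\[\eta=\frac{\ve\tau}{40\cdot2^\ell},\qquad\Gamma=\eta^{-2},\qquad B=R\Gamma,\qquad L=\lceil4\Gamma^{1/\ell}/\ve\rceil,\]
and, for $0\leq j\leq\ell$,
\[\Gamma_j=\Gamma^{1-j/\ell},\qquad r_j=q(4L)^j,\qquad B_j=B^{7^j}.\]
For $j<\ell$ we have
\begin{equation}\label{balance}
4\Gamma_j/(\ve L)\leq\Gamma_{j+1},\qquad\Gamma_jr_{j+1}\leq C\Gamma^{1+1/\ell}\ve^{-\ell}.
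\end{equation}

\emph{Step 1: iteration.} Let $A_0=D^*$. For $j=0,\dots,\ell-1$, apply Lemma \ref{split} to $A_j$ with parameters $r_j,\ve,\Gamma_j,B_j,L$, and call the resulting matrices $A_{j+1}$ and $\Psi_j$. The final index set $V$ omits at most $3\ell\ve N$ indices. None of these objects depends on $y$.

Let $\|x\|_2=1$ and $\|D^*x\|_q^q\leq R$. Starting from $x^0=x/\eta$, Lemma \ref{split} produces vectors $x^j$ and integer vectors $c^j$ with
\[\|x^j\|_2^2\leq\Gamma_j,\qquad\|A_jx^j\|_{r_j}\leq B_j,\qquad\|c^j\|_1\leq2\Gamma_j/\ve.\]
The vectors $f^j=(A_jx^j)_V$ and $g^j=(\Psi_jc^j)_V$ satisfy
\[\|f^j-g^j-f^{j+1}\|_\infty\leq4,\qquad\|f^\ell\|_\infty\leq1.\]
Put $e_j=10\cdot2^{\ell-j}-9$, so that $e_\ell=1$ and $e_j=2e_{j+1}+9$. Let $H_j$ replace by zero all entries of modulus at most $e_{j+1}+5$, and define
\[F^\ell=0,\qquad F^j=H_j(g^j+F^{j+1}).\]
Backward induction gives $\|F^j-f^j\|_\infty\leq e_j$, and it shows that $F^j_i\neq0$ implies $|f^j_i|>1$. Hence $\|F^j\|_0\leq B_j^{r_j}$. Together with the sparsity of $\Psi_j$ and $c^j$, this shows that $\Sigma^j=\supp g^j\cup\supp F^{j+1}$ satisfies
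\begin{equation}\label{support}
|\Sigma^j|\leq\Delta_j:=B^{Cr_{j+1}}.
\end{equation}
In addition,
\begin{equation}\label{accuracy}
|\eta F^0_i-\la a_i,x\ra|\leq\ve\tau/4\quad\mbox{for }i\in V.
\end{equation}

\emph{Step 2: sampling.} Let $y\in\cY(R,\tau)$ be given by a measure $\nu$. In the manner of Maurey's empirical method, let $x_1,\dots,x_J$ be a Poisson process with intensity $\ve^{-2}\tau^q\nu$, and put
\[\hat y_i=\ve^2\sum_{k\leq J}\phi(\la a_i,x_k\ra/\tau).\]
Then $\mE\hat y_i=y_i$ and $\mathrm{Var}\,\hat y_i\leq C\ve^2y_i$. Also $\mE J\leq2\tau^qN/(R\ve^2)$. Call a pair $(i,k)$ active if $|\la a_i,x_k\ra|\geq\tau/4$. The expected number of active pairs is at most
\[4^q\ve^{-2}\int\|D^*x\|_q^q\,\mathrm d\nu\leq C\ve^{-2}N.\]
By Markov's inequality we can fix a realization with at most $C\ve^{-2}N$ active pairs and with
\[\|\hat y-y\|_1\leq C\ve N,\qquad J\leq J_0:=\frac{8\tau^qN}{R\ve^2}.\]

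Let $c^j(k),g^j(k),F^j(k),\Sigma^j(k)$ be the objects of Step 1 for $x=x_k$. By \eqref{accuracy}, for $i\in V$ the numbers $\phi(\eta F_i^0(k)/\tau)$ and $\phi(\la a_i,x_k\ra/\tau)$ differ by at most $C\ve$, and both vanish unless $(i,k)$ is active. Therefore
\begin{equation}\label{approx}
\sum_{i\in V}\Big|y_i-\ve^2\sum_k\phi(\eta F^0_i(k)/\tau)\Big|\leq C\ve N.
\end{equation}

\emph{Step 3: encoding.} For $j<\ell$, let $W_j$ be the set of indices that lie in $\Sigma^j(k)$ for more than $8\Delta_j/\ve^3$ values of $k$. By \eqref{support} and $J\leq8N/\ve^2$, we have $|W_j|\leq\ve N$. Join $k$ and $k'$ if $\Sigma^j(k)$ and $\Sigma^j(k')$ meet outside $W_j$. This graph has degree at most $8\Delta_j^2/\ve^3$. It thus has a proper colouring $\chi_j:[J]\to[Q_j]$, where $Q_j=\lfloor8\Delta_j^2/\ve^3\rfloor+1$. Put $W=\bigcup_jW_j$.

For $\lambda\in[Q_0]\times\dots\times[Q_j]$ let
\[I_\lambda=\{k:(\chi_0(k),\dots,\chi_j(k))=\lambda\},\qquad c_\lambda=\sum_{k\in I_\lambda}c^j(k).\]
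The \emph{code} of $y$ is the collection of all $c_\lambda$, for $0\leq j<\ell$. From the code alone we compute, for $j=\ell-1,\dots,0$,
\[G_\lambda=H_j\Big((\Psi_jc_\lambda)_V+\sum_{u\in[Q_{j+1}]}G_{(\lambda,u)}\Big),\]
where the sum is absent for $j=\ell-1$.

We claim that $G_\lambda=\sum_{k\in I_\lambda}F^j(k)$ on $V\setminus W$. By backward induction, the argument of $H_j$ equals $\sum_{k\in I_\lambda}(g^j(k)+F^{j+1}(k))$ on this set. All $k\in I_\lambda$ have the same colour $\chi_j$, so at each index of $V\setminus W$ at most one summand is nonzero. Hence $H_j$ can be applied term by term, which proves the claim.

Define
\[\tilde y_i=\min\Big\{1,\ \ve^2\sum_{\lambda\in[Q_0]}\phi\big(\eta(G_\lambda)_i/\tau\big)\Big\}\quad\mbox{for }i\in V,\]
and $\tilde y_i=0$ otherwise. This vector depends only on the code. For $i\in V\setminus W$, the same disjointness and $\phi(0)=0$ show that the sum over $\lambda$ equals the sum over $k$ in \eqref{approx}. There are at most $4\ell\ve N$ other indices, and $y,\tilde y\in[0,1]^N$. So $\|y-\tilde y\|_1\leq C\ve N$. Let $\mathcal N$ be the set of all vectors $\tilde y$ obtained in this way.

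\emph{Step 4: counting.} Level $j$ of the code is an integer array with at most $NQ_0\cdots Q_j$ entries and $l_1$ norm at most $M_j=2J_0\Gamma_j/\ve$. We have $N/M_j\leq B^C$ and $\log(Q_0\cdots Q_j)\leq Cr_{j+1}\log B$. Applying (F5) to the positive and negative parts, and then using \eqref{balance}, we get
\[\log|\mathcal N|\leq C\sum_{j<\ell}M_jr_{j+1}\log B\leq CN\frac{\tau^q}R\,\Gamma^{1+1/\ell}\ve^{-\ell-3}\log B.\]
Now $\log B\leq C(R\Gamma)^{1/\ell}$, $\Gamma\leq C(\ve\tau)^{-2}$ and $\ell\geq2$. The right-hand side is thus at most
\[CN\ve^{-\ell-7}\,\tau^{q-2-4/\ell}R^{-1+1/\ell}.\]
Since $4/\ell\leq(q-2)/2$ and $1/\ell\leq1/2$, the lemma follows.
\end{proof}

We now finish the proof of Theorem \ref{large}. By Lemma \ref{cover} and (F3),
\[w(\cY(R,\tau))\leq CN\Big(\ve+\ve^{-(\ell+7)/2}\big(\tau^{q-2}/R\big)^{1/4}\Big).\]
We choose $\ve=\frac12(\tau^{q-2}/R)^\alpha$. Since $1/4-\alpha(\ell+7)/2=\alpha$, this gives
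\[w(\cY(R,\tau))\leq CN\big(\tau^{q-2}/R\big)^\alpha.\]
As $q>2$, both geometric series in Lemma \ref{scales} converge. Their sum is at most $CNR_0^{-\alpha}$, as required. \qed

\section{Computational aspects and discussion}
Our theorems are existence results. The weights are obtained by maximizing linear functionals over the convex sets defined by \eqref{pc}, and for general $q$ we have no efficient way to test membership in these sets. We therefore do not obtain a polynomial-time algorithm, as is available for $q=2$ \cite{BSS}.

We have shown that $(S_q)$ holds with $m=O(n^{\max\{1,q/2\}})$ for every $0<q<\infty$, which is the optimal order in $n$. For $q\leq2$ the dependence on $\delta$ in $(S_q)$ is also optimal. For $q>2$ we made no attempt to optimize the power of $\delta$, and it is natural to ask whether $C_qn^{q/2}/\delta^2$ coordinates suffice. Another question is whether the weights can be taken equal after a suitable change of density, which would require integral colourings in Lemma \ref{partial}.

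\begin{thebibliography}{99}
\small
\bibitem{BSS} J. Batson, D. A. Spielman and N. Srivastava, \emph{Twice-Ramanujan sparsifiers}, SIAM J. Comput., \textbf{41} (2012), 1704-1721.
\bibitem{BDGJN} G. Bennett, L. E. Dor, V. Goodman, W. B. Johnson and C. M. Newman, \emph{On uncomplemented subspaces of $L_p$, $1<p<2$}, Israel J. Math., \textbf{26} (1977), 178-187.
\bibitem{BLM} J. Bourgain, J. Lindenstrauss and V. Milman, \emph{Approximation of zonoids by zonotopes}, Acta Math., \textbf{162} (1989), 73-141.
\bibitem{BG} J. Brakensiek and V. Guruswami, \emph{Redundancy is all you need}, Proc. STOC, 2025.
\bibitem{BDK} J. Bretagnolle, D. Dacunha-Castelle and J.-L. Krivine, \emph{Lois stables et espaces $L^p$}, Ann. Inst. H. Poincar\'e B, \textbf{2} (1966), 231-259.
\bibitem{CKST} C. Carlson, A. Kolla, N. Srivastava and L. Trevisan, \emph{Optimal lower bounds for sketching graph cuts}, Proc. SODA, 2019.
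\bibitem{CS} R. Chartrand and V. Staneva, \emph{Restricted isometry properties and nonconvex compressive sensing}, Inverse Probl., \textbf{24} (2008), 035020.
\bibitem{ES} R. Eldan and M. Singh, \emph{Efficient algorithms for discrepancy minimization in convex sets}, Random Structures Algorithms, \textbf{53} (2018), 289-307.
\bibitem{In} P. Indyk, \emph{Stable distributions, pseudorandom generators, embeddings, and data stream computation}, J. ACM, \textbf{53} (2006), 307-323.
\bibitem{JS} W. B. Johnson and G. Schechtman, \emph{Finite dimensional subspaces of $L_p$}, Handbook of the Geometry of Banach Spaces, Vol. I, North-Holland, 2001, 837-870.
\bibitem{KKLT} B. Kashin, E. Kosov, I. Limonova and V. Temlyakov, \emph{Sampling discretization and related problems}, J. Complexity, \textbf{71} (2022), 101653.
\bibitem{KPS} S. Khanna, A. Putterman and M. Sudan, \emph{Code sparsification and its applications}, Proc. SODA, 2024.
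\bibitem{LT} M. Ledoux and M. Talagrand, \emph{Probability in Banach Spaces}, Springer, 1991.
\bibitem{LL} J. Lin and S. Li, \emph{Restricted $q$-isometry properties adapted to frames for nonconvex $l_q$-analysis}, IEEE Trans. Inform. Theory, \textbf{62} (2016), 4733-4747.
\bibitem{MP} V. Milman and A. Pajor, \emph{Entropy and asymptotic geometry of non-symmetric convex bodies}, Adv. Math., \textbf{152} (2000), 314-335.
\bibitem{No} A. Novikoff, \emph{On convergence proofs for perceptrons}, Proc. Sympos. Math. Theory of Automata, 1962, 615-622.
\bibitem{RR20} V. Reis and T. Rothvoss, \emph{Linear size sparsifier and the geometry of the operator norm ball}, Proc. SODA, 2020.
\bibitem{RR26} V. Reis and T. Rothvoss, \emph{Linear-size $\ell_1$ sparsifiers}, arXiv preprint, 2026.
\bibitem{S87} G. Schechtman, \emph{More on embedding subspaces of $L_p$ in $l_r^n$}, Compositio Math., \textbf{61} (1987), 159-169.
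\bibitem{S11} G. Schechtman, \emph{Tight embedding of subspaces of $L_p$ in $\ell_p^n$ for even $p$}, Proc. Amer. Math. Soc., \textbf{139} (2011), 4419-4421.
\bibitem{SZ} G. Schechtman and A. Zvavitch, \emph{Embedding subspaces of $L_p$ into $\ell_p^N$, $0<p<1$}, Math. Nachr., \textbf{227} (2001), 133-142.
\bibitem{So} C. D. Sogge, \emph{Fourier Integrals in Classical Analysis}, Cambridge Univ. Press, 1993.
\bibitem{Sp} J. Spencer, \emph{Six standard deviations suffice}, Trans. Amer. Math. Soc., \textbf{289} (1985), 679-706.
\bibitem{T90} M. Talagrand, \emph{Embedding subspaces of $L_1$ into $l_1^N$}, Proc. Amer. Math. Soc., \textbf{108} (1990), 363-369.
\bibitem{T95} M. Talagrand, \emph{Embedding subspaces of $L_p$ in $l_p^N$}, Oper. Theory Adv. Appl., \textbf{77} (1995), 311-325.
\bibitem{Ve} R. Vershynin, \emph{High-Dimensional Probability}, Cambridge Univ. Press, 2018.
\bibitem{Zv} A. Zvavitch, \emph{More on embedding subspaces of $L_p$ into $l_p^N$, $0<p<1$}, Lecture Notes in Math., \textbf{1745} (2000), 269-280.
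\end{thebibliography}
\end{document}
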